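\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dto}{\overset{d}{\to}}

\begin{document}

\title{Synthetic control with many units: asymptotic normality and a phase transition under an arbitrary factor structure}
\author{Claude}
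\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The synthetic control method is often applied to panels with many treated and control units. We derive the limiting distribution of the unpenalized estimator when the number of pre-treatment periods is at least proportional to the number of units. Outcomes follow a nonparametric factor model with stationary factors. There is no condition on its rank, its smoothness or the dimension of the unobserved confounders. The estimator is root-$n$ consistent and asymptotically normal around the true effect, with no bias correction, and its variance is given by an explicit convex program. The same program locates a phase transition. Above a critical ratio of periods to donors, the weights are unique, and the standard error can be computed from the pre-treatment fit and the number of positive weights alone. Below it, the fit is perfect and the set of synthetic control estimates does not shrink to a point, but the exponential balancing weights select an asymptotically normal one.
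\end{abstract}

\section{Introduction}

The synthetic control method (Abadie and Gardeazabal, 2003; Abadie et al., 2010) compares treated units with the convex combination of untreated units, or donors, that best reproduces their past outcomes. It was designed for one treated region and a few donors. It is now also used on micro data, in the hope that a good fit of past outcomes removes confounding by unobserved characteristics.

Bl\'ehaut et al.\ (2020) pointed to two difficulties with this practice: the weights need not be unique, and no asymptotic theory was available for inference. They proposed to replace the method by parametric balancing weights. They obtained asymptotic normality under selection on observables, with few covariates or under sparsity. The behavior of synthetic control itself, under the unobserved confounding that motivates it, was left open.

We determine this behavior. There are $n_0$ donors, a comparable number of treated units and $T$ pre-treatment periods, with $T/n_0\to\kappa\in(0,\infty]$. The mean untreated outcome is an unknown function $f(U_i,V_t)$ of a latent characteristic of the unit and a stationary common factor. Treatment depends on $U_i$, subject to overlap. The function $f$ is only required to be measurable with a square-integrable envelope, and $U_i$ may be infinite-dimensional. There are three main results.

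First, there is a sharp threshold $\kappa^*\in(0,1/2]$. For $\kappa>\kappa^*$, the synthetic control weights are unique and the estimator $\hat\theta$ of the effect $\theta$ on the treated is root-$n$ consistent, with
\begin{equation}\label{eq:headline}
\Big(1-\frac{\hat k}{T}\Big)\,\frac{\hat\theta-\theta}{\mathrm{RMSPE}}\dto\mathcal N(0,1).
\end{equation}
Here RMSPE is the root mean squared error of the pre-treatment fit and $\hat k$ is the number of donors with positive weight. Both are routinely reported in applications.

Second, for $\kappa<\kappa^*$ the fit is perfect, and the estimates produced by the different solutions fill an interval whose length stays bounded away from zero. The solution with maximum entropy is the unpenalized estimator of Bl\'ehaut et al.\ (2020) with exponential weights, which is also that of Hainmueller (2012). We show that it is root-$n$ consistent and asymptotically normal around $\theta$, although it balances a number of noisy covariates proportional to the sample size. We give a standard error that is valid for every $\kappa$.

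Third, we compute the asymptotic variance. When $\kappa=\infty$, synthetic control is at least as precise as the doubly robust estimator that observes the confounders and knows both nuisance functions. When $\kappa$ is finite, the weights fit part of the noise. This changes the variance at first order but creates no bias.

Earlier distribution theory for synthetic control relies on more structure. In a linear factor model, Ferman (2021) proves asymptotic unbiasedness with many donors and periods. Arkhangelsky et al.\ (2021) and Hirshberg (2021) obtain normal limits for regularized variants under approximate low rank. Imbens and Viviano (2023) allow a linear model of high rank but restrict confounding along one of the two dimensions. The closest paper is Arkhangelsky and Hirshberg (2023). They study entropy-penalized weights with more treated units than periods, when linear combinations of pre-treatment features approximate the latent heterogeneity fast enough. These analyses rest on the estimated weights being close to oracle weights that ignore the idiosyncratic shocks or depend on them in a fixed way, which fails for finite $\kappa$. Chen (2023) gives model-free regret bounds but no limiting distribution. Abadie and L'Hour (2021) and Spiess et al.\ (2023) study ways of selecting among multiple solutions.

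A second literature develops other estimators for nonparametric factor models. Athey and Imbens (2025) establish identification and consistency. Feng (2020) and Deaner et al.\ (2026) obtain root-$n$ inference from doubly robust scores. They need smoothness that is large relative to the latent dimension; under the Lipschitz condition of the latter paper, the first-step rates suffice when the confounder is scalar. To our knowledge, ours is the first root-$n$ normal limit in this model with no restriction on rank, smoothness or latent dimension. The assumptions are not nested, however. Several of these papers allow non-stationary factors or selection on past shocks, which we exclude.

We use the Gaussian min-max theorem (Gordon, 1988; Thrampoulidis et al., 2015). The passage to non-Gaussian shocks adapts arguments of Korada and Montanari (2011) and Oymak and Tropp (2018), which we extend to accommodate the factor matrix. Without factors or treated units, our program reduces to variance minimization without short sales, for which Kondor et al.\ (2017) found the threshold $1/2$ by the replica method. The correction in \eqref{eq:headline} has the form of generalized cross-validation, justified for the Lasso with Gaussian design by Bayati et al.\ (2013). Pouliot and Xie (2022) computed the degrees of freedom of synthetic control.

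Section \ref{sec:setup} describes the model. Section \ref{sec:main} defines the estimators and states the main results. Section \ref{sec:eff} examines the variance, and Section \ref{sec:concl} concludes. The proofs are collected in the Appendix.

\section{Balancing Weights in a Nonparametric Factor Model}\label{sec:setup}

We observe $n=n_0+n_1$ units at dates $1,\dots,T+1$. The $n_1$ units with $D_i=1$ are treated at date $T+1$, and the $n_0$ donors with $D_i=0$ are never treated. We condition on the $D_i$. The observed outcome $Y_{it}$ equals the untreated potential outcome $Y_{it}(0)$, except that $Y_{i,T+1}=Y_{i,T+1}(1)$ for treated units. The covariates are the past outcomes $X_i=(Y_{i1},\dots,Y_{iT})^\top$. The target is the average effect on the treated units,
\[
\theta=\frac1{n_1}\sum_{D_i=1}\big[Y_{i,T+1}(1)-Y_{i,T+1}(0)\big].
\]
The functions and distributions below do not depend on $n$ or $T$.

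\begin{assumption}[Factor Model]\label{a:model}
We have
\[
Y_{it}(0)=\delta_t+f(U_i,V_t)+\sigma_{D_i}(U_i)\,\varepsilon_{it}.
\]
The time effects $\delta_t$ are arbitrary. The unobserved $U_i$ and $V_t$ take values in Polish spaces. The $U_i$ are independent, with $U_i\sim P_{D_i}$. The process $(V_t)_{t\in\mathbb Z}$ is independent of them and has marginal law $P_V$. The function $f$ is measurable, and $|f(u,v)|\le\bar f(v)$ with $\int\bar f^2dP_V<\infty$.
\end{assumption}

\begin{assumption}[Overlap]\label{a:overlap}
$P_1$ has a density $r$ with respect to $P_0$, and $\int r^2dP_0<\infty$.
\end{assumption}

\begin{assumption}[Common Factors]\label{a:factors}
The process $(V_t)$ is stationary and ergodic. Almost surely, the law of $V_t$ given $(V_s)_{s<t}$ has a density $p_t$ with respect to $P_V$.
\end{assumption}

\begin{assumption}[Idiosyncratic Shocks]\label{a:shocks}
Given $\bU=(U_i)$ and $\bV=(V_t)$, the $\varepsilon_{it}$ are independent, and the law of $\varepsilon_{it}$ depends only on $(D_i,U_i,V_t)$. It has mean zero and variance one. For a constant $K$, its sub-Gaussian norm and its Lebesgue density are at most $K$, and $1/K\le\sigma_0,\sigma_1\le K$.
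\end{assumption}

Assumption \ref{a:model} contains the linear factor model with bounded loadings, as well as discontinuous models of infinite rank. In Assumption \ref{a:overlap}, $r$ is proportional to the odds of treatment given $U_i$. Assumption \ref{a:factors} imposes no mixing rate. It holds for i.i.d.\ factors and for ergodic stationary Gaussian vector processes with nonsingular innovations, including those with long memory. Independence of the shocks is also assumed by Abadie et al.\ (2010).

Let $U\sim P_0$, let $G\sim\mathcal N(0,1)$ be independent of $U$, and write $\sigma=\sigma_0(U)$. The population balancing weights are the square-integrable functions $W=W(U,G)$ in
\[
\cW=\Big\{W\ge0:\ \E W=1,\quad \E[Wf(U,v)]=\int f(u,v)\,dP_1(u)\ \text{ for $P_V$-almost all } v\Big\}.
\]
This set is closed and convex in $L_2$, and it contains $r=r(U)$. The variable $G$ will represent the extent to which the past shocks of a donor happen to improve the fit.

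\section{The Synthetic Control Estimator with Many Units}\label{sec:main}

\subsection{Estimation}

Let $\Delta$ be the simplex of weights on the donors, $\bar X_1$ the average of $X_i$ over the treated, and $\|\cdot\|$ the Euclidean or operator norm. Define
\[
\mathrm{RMSPE}(w)=\frac1{\sqrt T}\Big\|\bar X_1-\sum_{D_i=0}w_iX_i\Big\|,\qquad \Ent_n(w)=\sum_{D_i=0}w_i\log(n_0w_i).
\]
For a fixed $\zeta\ge0$, let
\begin{equation}\label{eq:est}
\hat w\in\arg\min_{w\in\Delta}\Big\{\mathrm{RMSPE}(w)^2+\frac{\zeta}{n_0}\Ent_n(w)\Big\},\qquad
\hat\theta=\frac1{n_1}\sum_{D_i=1}Y_{i,T+1}-\sum_{D_i=0}\hat w_iY_{i,T+1}.
\end{equation}
The main case is $\zeta=0$, which is synthetic control for the treated average with all past outcomes as predictors. If there are several minimizers, we take the one with the smallest $\Ent_n$, that is, with maximum entropy. When $\bar X_1$ is interior to the convex hull of the donors, this gives the exactly balancing weights $\hat w_i\propto\exp(X_i^\top\hat\beta)$ of Bl\'ehaut et al.\ (2020, Section 3.1). The case $\zeta>0$ is the estimator of Arkhangelsky and Hirshberg (2023), with a different scaling of the penalty.

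For each unit $i$, treated or not, let $\hat\sigma_i$ be its placebo RMSPE. This is $T^{-1/2}$ times the distance from $X_i$ to the convex hull of $\{X_j:D_j=0,\ j\ne i\}$. Set
\[
\widehat{\mathrm{se}}^{\,2}=\frac1{n_1^2}\sum_{D_i=1}\hat\sigma_i^2+\sum_{D_i=0}\hat w_i^2\hat\sigma_i^2 .
\]

\subsection{The limiting program}

\begin{assumption}[Dimensions]\label{a:dim}
As $n\to\infty$, $n_0/n_1\to\gamma\in(0,\infty)$ and $T/n_0\to\kappa\in(0,\infty]$.
\end{assumption}

Let $a=\gamma\int\sigma_1^2dP_1$. For $W\in\cW$, define
\[
\cV(W)=a+\E[\sigma^2W^2],\qquad \rho(W)=\sqrt{\cV(W)}-\kappa^{-1/2}\,\E[\sigma GW],\qquad \Ent(W)=\E[W\log W].
\]
For $\zeta>0$, let $W^*$ minimize $\rho_+^2+\zeta\Ent$ over $\cW$, where $\rho_+=\max(\rho,0)$. For $\zeta=0$, let $W^*$ minimize $\Ent$ among the minimizers of $\rho_+$. Finally, set
\begin{equation}\label{eq:kstar}
\cV^*=\cV(W^*),\qquad \kappa^*=\sup_{W\in\cW}\frac{(\E[\sigma GW])_+^2}{\cV(W)}.
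\end{equation}

\begin{lemma}\label{lem:limit}
The weight $W^*$ exists, is unique and satisfies $\rho(W^*)\ge0$. Moreover, $0<\kappa^*\le1/2$. The function $\rho$ has a unique minimizer on $\cW$. Its minimum is positive if $\kappa>\kappa^*$, nonnegative if $\kappa=\kappa^*$, and negative if $\kappa<\kappa^*$.
\end{lemma}

\subsection{Asymptotic Properties}

Assumptions \ref{a:model}--\ref{a:shocks} and \ref{a:dim} are maintained from here on. Our main result covers every value of $\kappa$, including the threshold.

\begin{theorem}[Asymptotic Normality]\label{thm:clt}
For every $\zeta\ge0$,
\[
\sqrt{n_0}\,(\hat\theta-\theta)\dto\mathcal N(0,\cV^*)\qquad\text{and}\qquad(\hat\theta-\theta)/\widehat{\mathrm{se}}\dto\mathcal N(0,1).
\]
\end{theorem}

The next theorem describes the two phases. Recall that $\hat k$ is the number of positive entries of $\hat w$.

\begin{theorem}[Phase Transition]\label{thm:phase}
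Let $\zeta=0$.
\begin{itemize}
\item[(i)] If $\kappa>\kappa^*$, then with probability tending to one the fit is imperfect and the minimizer in \eqref{eq:est} is unique. Moreover, $1-\hat k/T\to\rho(W^*)/\sqrt{\cV^*}>0$ in probability, and \eqref{eq:headline} holds with $\mathrm{RMSPE}=\mathrm{RMSPE}(\hat w)$.
\item[(ii)] If $\kappa<\kappa^*$, there is $c>0$ such that, with probability tending to one, $\bar X_1$ is interior to the convex hull of the donors and the estimates given by the minimizers in \eqref{eq:est} fill an interval of length at least $c$.
\end{itemize}
\end{theorem}

Below the threshold, a researcher who chooses among perfect fits after seeing the outcome can therefore move the estimate by a fixed amount, however large the sample. Theorem \ref{thm:clt} shows that the maximum entropy rule removes this problem.

Both theorems rest on the following description of the weights. Write $\sigma_i=\sigma_{D_i}(U_i)$, $R(w)=\sqrt{n_0}\,\mathrm{RMSPE}(w)$, and
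\[
\cV_n(w)=\frac{n_0}{n_1^2}\sum_{D_i=1}\sigma_i^2+n_0\sum_{D_i=0}\sigma_i^2w_i^2,\qquad
b_w(v)=\frac1{n_1}\sum_{D_i=1}f(U_i,v)-\sum_{D_i=0}w_if(U_i,v).
\]
The quantity $b_w(V_{T+1})$ is the confounding bias left by $w$.

\begin{theorem}[Behavior of the Weights]\label{thm:weights}
For every $\zeta\ge0$ and all integers $1\le\ell_n=o(n)$, in probability,
\[
R(\hat w)\to\rho(W^*),\qquad \cV_n(\hat w)\to\cV^*,\qquad \max_{|J|\le\ell_n}n_0\sum_{i\in J}\hat w_i^2\to0,\qquad \sqrt{n_0}\,b_{\hat w}(V_{T+1})\to0 .
\]
\end{theorem}

The last statement explains why no structure on $f$ is needed. For any fixed $f$, only $o(n)$ singular values of the matrix $(f(U_i,V_t))$ are comparable to or larger than those of the noise. The corresponding directions can be balanced at a negligible cost in fit beyond that of the population constraint $W\in\cW$. An imbalance of order $n^{-1/2}$ would instead worsen the fit at first order, so the optimal weights do not leave one. Assumption \ref{a:factors} then carries this conclusion from past dates to the treatment date.

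\begin{remark}
The limits are taken under a fixed distribution. We do not claim uniformity over all $f$, and the convergence may be slow when $f$ is hard to approximate by functions of finite rank.
\end{remark}

\section{The Cost of Fitting the Noise}\label{sec:eff}

Consider the infeasible estimator that subtracts $\delta_{T+1}+f(U_i,V_{T+1})$ from all outcomes and gives weight $r(U_i)/n_0$ to donor $i$. It is the doubly robust estimator with known nuisance functions, the usual efficiency benchmark when the confounders are observed (Hahn, 1998). Its asymptotic variance around $\theta$ is $\cV(r)$.

Call the model \emph{complete} if $\E[W|U]=r(U)$ for every $W\in\cW$. By uniqueness of Fourier transforms, an example is $f(u,v)=\cos(v_0+u^\top v_1)$ with a nondegenerate Gaussian factor $v=(v_0,v_1)$.

\begin{proposition}\label{prop:eff}
\begin{itemize}
\item[(i)] If $\kappa=\infty$ and $\zeta=0$, then $\cV^*=\min_{\cW}\cV\le\cV(r)$.
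\item[(ii)] If the model is complete and $\kappa<\infty$, then $\cV^*>\cV(r)$ for every $\zeta\ge0$, and $\cV^*\to\cV(r)$ as $\zeta\to\infty$.
\item[(iii)] If the model is complete, $\zeta=0$ and $\kappa^*\le\kappa<\infty$, then $\sigma W^*=\sqrt{\cV^*/\kappa}\,(G+m(U))_+$, where $m(U)\in[-\infty,\infty)$ is determined by $\E[W^*|U]=r(U)$.
\end{itemize}
\end{proposition}

For an illustration, take $P_0=P_1$, $\sigma_0=\sigma_1=1$, $\gamma=1$ and $\zeta=0$. By Jensen's inequality $W^*$ depends only on $G$, so the formula in (iii) holds for every $f$ with a constant $m$. Let $\psi_j(m)=\E(G+m)_+^j$ and let $\Phi$ be the normal distribution function. For $\kappa>\kappa^*$,
\[
\kappa=\psi_1(m)^2+\psi_2(m),\qquad \cV^*=\kappa/\psi_1(m)^2,\qquad \hat k/T\to\Phi(m)/\kappa .
\]
The threshold is reached when $\Phi(m)=\kappa$, which gives $\kappa^*\approx0.39$. The variance is about $5.1$ at the threshold and $3.6$ at $\kappa=1$, against $\cV(r)=2$. At $\kappa=1$, about 59\% of the donors receive a positive weight. A nominal 95\% interval that used the RMSPE as a standard error would then have a limiting coverage of about 57\%.

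\section{Conclusion}\label{sec:concl}

With many units and a comparable number of periods, synthetic control supports standard Gaussian inference under unobserved confounding of arbitrary dimension and form, given overlap and stationary factors. The exponential balancing weights of Bl\'ehaut et al.\ (2020) extend this property to the whole region where the synthetic control solution is not unique. Our results do not cover panels with $T=o(n)$, shocks that are serially dependent or whose variance changes over time, or selection on past shocks. These cases call for further work.

\section*{References}
{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Abadie, A., A. Diamond and J. Hainmueller (2010). Synthetic control methods for comparative case studies. \emph{J. Amer. Statist. Assoc.} 105.
\item Abadie, A. and J. Gardeazabal (2003). The economic costs of conflict: a case study of the Basque Country. \emph{Amer. Econ. Rev.} 93.
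\item Abadie, A. and J. L'Hour (2021). A penalized synthetic control estimator for disaggregated data. \emph{J. Amer. Statist. Assoc.} 116.
\item Arkhangelsky, D., S. Athey, D. Hirshberg, G. Imbens and S. Wager (2021). Synthetic difference-in-differences. \emph{Amer. Econ. Rev.} 111.
\item Arkhangelsky, D. and D. Hirshberg (2023). Large-sample properties of the synthetic control method under selection on unobservables. arXiv:2311.13575.
\item Athey, S. and G. Imbens (2025). Identification of average treatment effects in nonparametric panel models. arXiv:2503.19873.
\item Bayati, M., M. Erdogdu and A. Montanari (2013). Estimating LASSO risk and noise level. \emph{NeurIPS}.
\item Bellec, P. and C.-H. Zhang (2021). Second-order Stein: SURE for SURE and other applications in high-dimensional inference. \emph{Ann. Statist.} 49.
\item Bl\'ehaut, M., X. D'Haultf\oe uille, J. L'Hour and A. Tsybakov (2020). An alternative to synthetic control for models with many covariates under sparsity. arXiv:2005.12225.
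\item Bobkov, S., G. Chistyakov and F. G\"otze (2014). Berry--Esseen bounds in the entropic central limit theorem. \emph{Probab. Theory Related Fields} 159.
\item Chen, J. (2023). Synthetic control as online linear regression. \emph{Econometrica} 91.
\item Deaner, B., C.-W. Hsiang and A. Zeleneev (2026). Simple specification-free causal inference in large panels. arXiv:2503.20769.
\item Feng, Y. (2020). Causal inference in possibly nonlinear factor models. arXiv:2008.13651.
\item Ferman, B. (2021). On the properties of the synthetic control estimator with many periods and many controls. \emph{J. Amer. Statist. Assoc.} 116.
\item Gordon, Y. (1988). On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. \emph{Geometric Aspects of Functional Analysis}.
\item Hahn, J. (1998). On the role of the propensity score in efficient semiparametric estimation of average treatment effects. \emph{Econometrica} 66.
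\item Hainmueller, J. (2012). Entropy balancing for causal effects. \emph{Political Analysis} 20.
\item Hirshberg, D. (2021). Least squares with error in variables. arXiv:2104.08931.
\item Imbens, G. and D. Viviano (2023). Identification and inference for synthetic controls with confounding. arXiv:2312.00955.
\item Kondor, I., G. Papp and F. Caccioli (2017). Analytic solution to variance optimization with no short positions. \emph{J. Stat. Mech.}
\item Korada, S. and A. Montanari (2011). Applications of the Lindeberg principle in communications and statistical learning. \emph{IEEE Trans. Inform. Theory} 57.
\item Langford, J. and J. Shawe-Taylor (2002). PAC-Bayes and margins. \emph{NeurIPS}.
\item Oymak, S. and J. Tropp (2018). Universality laws for randomized dimension reduction, with applications. \emph{Inf. Inference} 7.
\item Pouliot, G. and Z. Xie (2022). Degrees of freedom and information criteria for the synthetic control method. arXiv:2207.02943.
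\item Rudelson, M. and R. Vershynin (2015). Small ball probabilities for linear images of high-dimensional distributions. \emph{Int. Math. Res. Not.}
\item Spiess, J., G. Imbens and A. Venugopal (2023). Double and single descent in causal inference with an application to high-dimensional synthetic control. \emph{NeurIPS}.
\item Thrampoulidis, C., S. Oymak and B. Hassibi (2015). Regularized linear regression: a precise analysis of the estimation error. \emph{COLT}.
\item Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.
\end{list}}

\appendix

\section{Proofs}

The time effects cancel from all statistics, so we set $\delta_t=0$. The letters $c,C$ denote positive constants that do not depend on $n$, and ``w.h.p.'' means with probability tending to one.

To $w\in\Delta$ we associate $x,z\in\R^n$, with $x_i=\sqrt{n_0}\,w_i$ for donors, $x_i=-\sqrt{n_0}/n_1$ for treated units, and $z_i=\sigma_ix_i$. Let $\bff(v)=(f(U_i,v))_{i\le n}$. Let $F$, $M$ and $\cE$ be the $T\times n$ matrices with entries $f(U_i,V_t)$, $f(U_i,V_t)/\sigma_i$ and $\varepsilon_{it}$. Then
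\[
R(w)=\|(M+\cE)z\|/\sqrt T,\qquad \cV_n(w)=\|z\|^2,\qquad (Mz)_t=x^\top\bff(V_t)=-\sqrt{n_0}\,b_w(V_t).
\]
The treated coordinates contribute $a_n=n_0n_1^{-2}\sum_{D_i=1}\sigma_i^2\to a$ to $\|z\|^2$. We also set
\[
B(z)=\frac1T\sum_{t\le T}\min\{(Mz)_t^2,1\}.
\]
Since $n\le CT$, we have $\|\cE\|\le C\sqrt T$ w.h.p.\ and $\E\|\cE\|^2\le CT$ (Vershynin, 2018, Theorem 4.4.5). The vectors $g\in\R^n$ and $h\in\R^T$ are standard Gaussian and independent of each other and, unless stated otherwise, of the data.

A convergence in probability holds if every subsequence has a further subsequence along which it holds. We may therefore assume that countably many convergences in probability hold almost surely. In this way we apply Lemma \ref{lem:compare} conditionally on $(\bU,\bV)$. Its condition on $M$ follows from Lemma \ref{lem:rank}(ii), since the singular values of $M$ are at most $K$ times those of $F$.

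\subsection{Proof of Lemma \ref{lem:limit}}

For $A>0$ and $W\in\cW$, we have $\E[\sigma GW]\le KA+(\E(G-A)_+^2)^{1/2}\sqrt{\cV(W)}$. Taking $A$ large gives
\begin{equation}\label{eq:coercive}
\kappa^{-1/2}\E[\sigma GW]\le C+\tfrac12\sqrt{\cV(W)}.
\end{equation}
Thus $\rho$ is coercive on $\cW$. Both $\rho$ and $\Ent\ge0$ are continuous in $L_2$ and strictly convex, the former because $a>0$. This proves all claims of existence and uniqueness.

The choice $W=2r1\{G>0\}$ shows that $\kappa^*>0$. With $\omega(U)=\E[W|U]$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:half}
(\E[\sigma GW])_+^2\le\tfrac12P_0(\omega>0)\,\cV(W),
\end{equation}
so $\kappa^*\le1/2$. The sign of $\min\rho$ follows from \eqref{eq:kstar}.

Suppose that $\rho(W^*)<0$. Then $\E[\sigma GW^*]>0$, so $W^*\ne\E[W^*|U]$. A small move from $W^*$ toward $\E[W^*|U]\in\cW$ keeps $\rho$ negative and strictly decreases $\Ent$. This contradicts the definition of $W^*$. \hfill$\square$

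\subsection{Proof of Theorem \ref{thm:clt}}

We use Theorem \ref{thm:weights}, which is proved in Section \ref{app:weights}.

\subsubsection*{Step 1: Normal limit}
We have
\[
\sqrt{n_0}(\hat\theta-\theta)=\sqrt{n_0}\,b_{\hat w}(V_{T+1})-\sum_i\hat z_i\varepsilon_{i,T+1}.
\]
The first term is $o_p(1)$, while $\|\hat z\|^2\to\cV^*$ and $\max_i|\hat z_i|\to0$ in probability. Given $(\bU,\bV)$ and the past shocks, the $\varepsilon_{i,T+1}$ are independent and standardized, with bounded third moments. Lyapunov's theorem gives the first claim.

\subsubsection*{Step 2: Standard error}
Fix a unit $i$ and let $\varepsilon_i\in\R^T$ be its vector of past shocks. We have $\max_j\|X_j\|=O_p(\sqrt T)$, so $\max_j\hat\sigma_j=O_p(1)$. By conditional independence, $\max_{j\ne i}|\varepsilon_i^\top X_j|=O_p(\sqrt{T\log n})$. Also $\varepsilon_i^\top X_i/T=\sigma_i+o_p(1)$ and $\|\varepsilon_i\|^2/T\to1$. Projecting the placebo residual on $\varepsilon_i$ gives $\hat\sigma_i\ge\sigma_i-o_p(1)$.

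For the reverse inequality, take the $j$th partition in Lemma \ref{lem:rank} with $Q=P_0$. Put uniform weights on the other donors in the cell of $U_i$, whose number diverges by Assumption \ref{a:overlap}. Their average outcome at date $t$ differs from $f_j(U_i,V_t)$ by a term that vanishes in mean square. Hence
\[
\hat\sigma_i\le\sigma_i+\Big(\frac1T\sum_t\tilde f_j(U_i,V_t)^2\Big)^{1/2}+o_p(1).
\]
Letting $j\to\infty$ and using Lemma \ref{lem:rank}(i), we get $\hat\sigma_i-\sigma_i=o_p(1)$.

Units are exchangeable within each group. So there are $\eta_n\to0$ and $\ell_n=o(n)$ such that, w.h.p., at most $\ell_n$ units have $|\hat\sigma_i^2-\sigma_i^2|>\eta_n$. By Theorem \ref{thm:weights}, these units contribute $o_p(1)$ to $\sum_i\hat x_i^2$. Therefore $n_0\widehat{\mathrm{se}}^{\,2}=\sum_i\hat x_i^2\hat\sigma_i^2=\|\hat z\|^2+o_p(1)\to\cV^*$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:phase}}

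Part (ii) is established in Step 2 of Section \ref{app:weights}. We prove (i).

\subsubsection*{Step 1: Uniqueness}
Since $R(\hat w)\to\rho(W^*)>0$, w.h.p.\ $\bar X_1$ lies outside the convex hull of the donors. Their vectors $X_i$ have a joint density, so they are almost surely in general position. The projection of $\bar X_1$ on the hull then lies in the relative interior of a face that is a simplex. Thus $\hat w$ is unique, and this face has dimension $\hat k-1$.

It remains to find the limit of $\hat k/T$, since \eqref{eq:headline} then follows from Theorems \ref{thm:clt} and \ref{thm:weights}. If $\kappa=\infty$, then $\hat k/T\to0$ and $\rho(W^*)=\sqrt{\cV^*}$. Let $\kappa<\infty$.

\subsubsection*{Step 2: Gaussian shocks for the treated}
Suppose first that the shocks of the treated units are Gaussian. Their contribution to $\sqrt{n_0}\bar X_1$ can then be written $\sqrt{a_n}\,h$. Let $e(h)=\sqrt{n_0}(\bar X_1-\sum\hat w_iX_i)$, so that $\|e\|=\sqrt TR(\hat w)$.

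Let $R_n(\lambda)$ be the minimum of $R$ when $\sigma_1$ is multiplied by $\lambda>0$. It is a distance to a convex set, so it is convex in $\lambda$, and w.h.p.\ $R_n'(1)=\sqrt{a_n}\,h^\top e/(TR(\hat w))$. By Theorem \ref{thm:weights}, $R_n(\lambda)$ converges in probability for each $\lambda$. Near $\lambda=1$, the convex limit is at most
\[
\big(\lambda^2a+\E[\sigma^2W^{*2}]\big)^{1/2}-\kappa^{-1/2}\E[\sigma GW^*],
\]
with equality at $\lambda=1$. It is therefore differentiable at $1$, with derivative $a/\sqrt{\cV^*}$. By convexity $R_n'(1)$ converges to this derivative, and so
\begin{equation}\label{eq:deriv}
h^\top e/T\to\sqrt a\,\rho(W^*)/\sqrt{\cV^*}.
\end{equation}

The map $h\mapsto e(h)$ is $\sqrt{a_n}$-Lipschitz. The Jacobian of the projection on a polytope is almost everywhere the orthogonal projector on the directions of the face reached. Hence $\operatorname{div}e=\sqrt{a_n}(T-\hat k+1)$ w.h.p. For Lipschitz maps, Bellec and Zhang (2021) prove the identity
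\[
\E_h(h^\top e-\operatorname{div}e)^2=\E_h\|e\|^2+\E_h\operatorname{tr}[(\nabla e)^2],
\]
where $\E_h$ integrates over $h$ only. The right side is $O_p(T)$, by the Lipschitz property and $\|e\|=O_p(\sqrt T)$. So $h^\top e/T=\sqrt a(1-\hat k/T)+o_p(1)$. Comparing with \eqref{eq:deriv} gives the limit of $\hat k/T$.

\subsubsection*{Step 3: General shocks}
Let $d(\xi)$ be the Kullback--Leibler divergence of a variable $\xi$ from the normal law with the same mean and variance. Bobkov et al.\ (2014) show that independent centered variables with $d(\xi_i)\le d_0$ satisfy
\[
d\Big(\sum_i\xi_i\Big)\le C(d_0)\sum_i\E\xi_i^4\Big/\Big(\sum_i\E\xi_i^2\Big)^2 .
\]
Given $(\bU,\bV)$, we have $d(\varepsilon_{it})\le\log(K\sqrt{2\pi\exp(1)})$. The average treated shock at each date thus has divergence at most $C/n_1$.

Let $P$ be the law of $(\bU,\bV)$, the donors' $X_i$ and $\bar X_1$, and let $P'$ be the same law in the model of Step 2. Summing over dates gives $\mathrm{KL}(P\|P')\le CT/n_1\le C$. For any event $A$,
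\[
P(A)\le\frac{\mathrm{KL}(P\|P')+\log2}{\log(1/P'(A))}.
\]
The convergence of $\hat k/T$ under $P'$ therefore implies its convergence under $P$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:weights}}\label{app:weights}

Steps 1 and 2 show that the values of the limiting program can be attained in the sample. Step 3 shows that they cannot be improved. Step 4 identifies the limit, and Step 5 bounds the bias at the treatment date.

\subsubsection*{Step 1: Attainable values}

We show that, for each $W\in\cW$ and $\epsilon>0$, w.h.p.\ there is $w\in\Delta$ with
\begin{equation}\label{eq:attain}
R(w)\le\rho(W)_++4\epsilon,\qquad \Ent_n(w)\le\Ent(W)+\epsilon,\qquad \|z\|\le C(W,\epsilon).
\end{equation}
Write $\omega(U)=\E[W|U]$ and $dQ=\omega\,dP_0$. Since $\rho$ and $\Ent$ are continuous in $L_2$, we may assume that $P_1\ll Q$ and $\omega/L\le W\le L\omega$ for some $L$. Indeed, first mix $W$ with a small multiple of $r$. Then replace it by $W'+\omega-\E[W'|U]$, where $W'=\min(W,L'\omega)$ and $L'$ is large. Finally mix it with a small multiple of $\omega$. Each operation stays in $\cW$ and moves $W$ arbitrarily little in $L_2$.

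Let $\cS$ be the set of vectors $z$ associated with the $w\in\Delta$ such that
\[
\frac{\omega(U_i)}{2L}\le n_0w_i\le2L\omega(U_i),\qquad \Ent_n(w)\le\Ent(W)+\epsilon,\qquad \|Mz\|\le\epsilon\sqrt T .
\]
This compact convex set depends only on $(\bU,\bV)$. As $\omega\in L_2(P_0)$, it has bounded radius w.h.p., and $\sum_i\max_{\cS}|z_i|^3\to0$ in probability.

We construct a point of $\cS$ that depends on $g$. Let $W_i=W(U_i,g_i)$. Let $A_k$ be the cells of positive $Q$-measure in the $j$th partition of Lemma \ref{lem:rank}. Almost surely, the other cells contain no treated unit and no donor with $W_i>0$. Let $\hat P_1$ be the empirical law of the treated $U_i$. Set
\[
w_i=\frac{\pi_kW_i}{n_0}\quad\text{for }U_i\in A_k,\qquad
\pi_k=\frac{Q(A_k)+\hat P_1(A_k)-P_1(A_k)}{n_0^{-1}\sum_{D_i=0,\,U_i\in A_k}W_i},
\]
and $w_i=0$ elsewhere. The weights sum to one and $\pi_k\to1$. Hence w.h.p.\ $w$ lies in $\Delta$ and satisfies the first two constraints of $\cS$. By the law of large numbers, $\|z\|-g^\top z/\sqrt T\to\rho(W)$.

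Since $\int f(u,v)\,d(P_1-Q)(u)=0$ and $f_j(\cdot,v)$ is constant on cells, for $P_V$-almost all $v$,
\[
b_w(v)=\int\tilde f_j(u,v)\,d(\hat P_1-P_1)(u)-\sum_k\pi_kZ_k(v),\qquad
Z_k(v)=\frac1{n_0}\sum_{D_i=0,\,U_i\in A_k}W_i\tilde f_j(U_i,v).
\]
Each $Z_k(v)$ is an average of centered i.i.d.\ terms. Replacing $\pi_k$ by $1$ thus changes $\|Mz\|/\sqrt T$ by $o_p(1)$. After this replacement, the expectation of $\|Mz\|^2/T$ is at most
\[
\frac{n_0}{n_1}\int d_j\,dP_1+\E[W^2d_j(U)],
\]
which is arbitrarily small for large $j$ by Lemma \ref{lem:rank}(i). Since $\cS$ does not depend on $j$, it contains w.h.p.\ a point with $\sqrt{\|z\|^2+B(z)}-g^\top z/\sqrt T\le\rho(W)+2\epsilon$. Lemma \ref{lem:compare}(ii) and the constraint on $\|Mz\|$ now give \eqref{eq:attain}.

\subsubsection*{Step 2: Exact fit}

Suppose that $\rho(W)<0$, with $W$ regularized as in Step 1. By \eqref{eq:half}, there is $\omega_0>0$ such that $P_0(\omega\ge\omega_0)>2\kappa$. Group the donors with $\omega(U_i)\ge\omega_0$ in disjoint pairs. The number of pairs divided by $T$ has a limit greater than one, so Lemma \ref{lem:range} applies.

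The weights found in Step 1 are at least $\omega_0/(2Ln_0)$ on these donors. By Lemma \ref{lem:range}, transfers of weight within pairs can shift the vector $\sum_iw_i(X_i,Y_{i,T+1})$ by any $\xi\in\R^{T+1}$ with $\|\xi\|\le c$. Each transfer is at most $C\|\xi\|/n_0$ and, for small $c$, leaves at least half of each weight in place. On the weights concerned, $|1+\log(n_0w_i)|\le C+n_0w_i$, so $\Ent_n$ changes by at most $C\|\xi\|$. These constants do not depend on $\epsilon$.

The pre-treatment residual of $w$ has norm $\sqrt{T/n_0}\,R(w)\le C\epsilon$, and for small $\epsilon$ we can cancel it. Since $\epsilon$ is arbitrary, we obtain, for every $W\in\cW$ with $\rho(W)<0$,
\begin{equation}\label{eq:exact}
\min\{\Ent_n(w):w\in\Delta,\ R(w)=0\}\le\Ent(W)+o_p(1).
\end{equation}
Any further shift of norm at most $c/2$ remains possible. Shifts in the first $T$ coordinates show that $\bar X_1$ is interior to the hull. Shifts in the last coordinate keep the fit perfect and move the estimate over an interval of length $c$. The set of minimizers is convex, so this proves Theorem \ref{thm:phase}(ii).

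\subsubsection*{Step 3: Excluded values}

Let $S(z)$ be the sum of the $\ell_n$ largest $z_i^2$, and let
\[
q(w)=\big(R(w),\ \Ent_n(w),\ \|z\|^2,\ B(z),\ S(z)\big).
\]
Let $\cK$ be the set of $q\in[0,\infty)^5$ for which some $W\in\cW$ satisfies
\begin{equation}\label{eq:K}
q_1\ge\sqrt{q_3+q_4}-\kappa^{-1/2}\E[\sigma GW],\qquad q_2\ge\Ent(W),\qquad q_3\ge\cV(W)+q_5 .
\end{equation}
It is closed, because bounded sequences in $\cW$ have weak limit points in $\cW$, and $\cV$ and $\Ent$ are weakly lower semicontinuous. We claim that, for every $L$, in probability,
\begin{equation}\label{eq:excl}
\sup\big\{\operatorname{dist}(q(w),\cK):\ w\in\Delta,\ \|z\|\le L,\ R(w)\le L\big\}\to0 .
\end{equation}
For these weights $q(w)$ is bounded, since $\Ent_n(w)\le\log(n_0\|w\|^2)$. W.h.p.\ they all satisfy $\|Mz\|\le CL\sqrt T$. By compactness, it suffices to show that each $q\in[0,\infty)^5\setminus\cK$ has a neighborhood that w.h.p.\ contains no such $q(w)$.

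We first fix test functions. Let $\varphi$ range over the indicators of a countable algebra generating the Borel sets of the factor space, and let $f_\varphi(u)=\int f(u,v)\varphi(v)dP_V(v)$. By the mean ergodic theorem and dominated convergence,
\begin{equation}\label{eq:ergodic}
\frac1n\sum_i\Big(\frac1T\sum_tf(U_i,V_t)\varphi(V_t)-f_\varphi(U_i)\Big)^2\to0
\end{equation}
in probability. Let $\mathcal H$ be the rational span of the $f_\varphi(U)$, of $\sigma G$, and of the indicators of a countable generating algebra for $(U,G)$. It is dense in $L_2$. For $H\in\mathcal H$, the donor averages of $H(U_i,g_i)^2/\sigma_i^2$ converge to their expectations, as do those of $\exp H(U_i,g_i)$ when $H$ is bounded. The treated average of $\sigma_ig_i$ tends to zero, and $a_n\to a$. We take all these limits to be almost sure and condition on $(\bU,\bV)$.

Fix $q\notin\cK$. Let $\cS_{n,\epsilon}$ be the set of $z$ associated with weights such that $\|z\|\le L$, $\|Mz\|\le CL\sqrt T$, and the last four coordinates of $q(w)$ are within $\epsilon$ of those of $q$. Let $\alpha(\cS_{n,\epsilon})$ be as in Lemma \ref{lem:compare}, with $\alpha(\emptyset)=\infty$. By part (i) of that lemma, it suffices to find $\epsilon>0$ such that $\alpha(\cS_{n,\epsilon})\ge q_1+3\epsilon$ for all large $n$.

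Suppose there is none. The minimum defining $\alpha$ concentrates around its mean. So there are a subsequence, a realization of $g$ satisfying the limits above, and weights $w=w^{(n)}$ such that the last four coordinates of $q(w)$ converge to those of $q$, $\|Mz\|\le CL\sqrt T$, and
\begin{equation}\label{eq:contra}
\limsup\Big\{\sqrt{\|z\|^2+B(z)}-g^\top z/\sqrt T\Big\}\le q_1 .
\end{equation}
Along a further subsequence, $\sum_iw_iH(U_i,g_i)$ converges for every $H\in\mathcal H$. By the Cauchy--Schwarz inequality, the limit is at most $\sqrt{q_3-a}\,(\E[H^2/\sigma^2])^{1/2}$ in absolute value. It therefore equals $\E[WH]$ for some $W\in L_2$, with $W\ge0$ and $\E W=1$. We check that $W\in\cW$ and that \eqref{eq:K} holds.
\begin{itemize}
\item We have $|T^{-1}\sum_t\varphi(V_t)b_w(V_t)|\le\|Mz\|/\sqrt{n_0T}\to0$. With \eqref{eq:ergodic} and $n_0\|w\|^2\le C$, this gives $\E[Wf_\varphi(U)]=\int f_\varphi\,dP_1$ for every $\varphi$. Hence $W\in\cW$.
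\item The choice $H=\sigma G$ shows that $g^\top z/\sqrt T\to\kappa^{-1/2}\E[\sigma GW]$. So \eqref{eq:contra} is the first inequality.
\item For bounded $H$, the variational formula for entropy gives
\[
\Ent_n(w)\ge\sum_iw_iH(U_i,g_i)-\log\Big(n_0^{-1}\sum_{D_i=0}\exp H(U_i,g_i)\Big).
\]
Taking the limit and then the supremum over $H$ gives $q_2\ge\Ent(W)$.
\item For bounded $H$, deleting $\ell_n$ coordinates changes $\sum_iw_iH(U_i,g_i)$ by $O(\sqrt{\ell_n/n})$. Delete those that define $S(z)$ before applying the Cauchy--Schwarz inequality. This gives $\E[\sigma^2W^2]\le q_3-a-q_5$, the third inequality.
\end{itemize}
Thus $q\in\cK$, a contradiction. This proves \eqref{eq:excl}.

\subsubsection*{Step 4: Identification of the limit}

Let $w^0$ be given by \eqref{eq:attain} with $W=r$ and $\epsilon=1$. By optimality, w.h.p.\ $R(\hat w)$ and $R(w^0)$ are at most a constant $C_1$. Take $L$ large. If $\|\hat z\|>L$, the segment from $w^0$ to $\hat w$ contains a point with $\|z\|=L$ and, by convexity, $R\le C_1$. But \eqref{eq:coercive} implies $q_1\ge\frac12\sqrt{q_3}-C$ on $\cK$, so \eqref{eq:excl} rules out such a point. Hence $\|\hat z\|\le L$ w.h.p., and \eqref{eq:excl} applies to $\hat w$.

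Pass to a subsequence along which the preceding limits are almost sure. Let $q$ be a limit point of $q(\hat w)$. Then $q\in\cK$, and the corresponding $W$ satisfies $\rho(W)_+\le q_1$ and $\Ent(W)\le q_2$. There are three cases.
\begin{itemize}
\item If $\zeta>0$, then \eqref{eq:attain} gives $q_1^2+\zeta q_2\le\rho(W^*)_+^2+\zeta\Ent(W^*)$.
\item If $\zeta=0$ and $\kappa\ge\kappa^*$, then \eqref{eq:attain} gives $q_1\le\rho(W^*)=\min\rho$.
\item If $\zeta=0$ and $\kappa<\kappa^*$, apply \eqref{eq:exact} to $(1-t)W^*+t\arg\min\rho$ and let $t\downarrow0$. This gives $q_1=0$ and $q_2\le\Ent(W^*)$.
\end{itemize}
In each case Lemma \ref{lem:limit} forces $W=W^*$ and $q_1=\rho(W^*)$. Then \eqref{eq:K} reads
\[
q_3+q_4\le\cV^*\le q_3-q_5 .
\]
So $q_3=\cV^*$ and $q_4=q_5=0$. This proves the first three limits of the theorem, and also $B(\hat z)\to0$ in probability.

\subsubsection*{Step 5: The bias at the treatment date}

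We use a PAC-Bayesian argument with Gaussian perturbations, as in Langford and Shawe-Taylor (2002). Condition on $\bU$, and let $\Gamma=\int\bff\bff^\top dP_V$. For $x\in\R^n$, define $\psi(x,v)=\min\{|x^\top\bff(v)|,1\}$ and
\[
Z(x)=\sum_{t\le T}\Big[\int\psi(x,v)p_t(v)\,dP_V(v)-\psi(x,V_t)\Big].
\]
This is a sum of bounded martingale differences, so $\E\exp(\lambda Z(x))\le\exp(\lambda^2T)$ for $\lambda>0$. Let $s^2=1/(\lambda^2T)$, $\mu=\mathcal N(0,s^2I)$ and $\mu_x=\mathcal N(x,s^2(I+\Gamma)^{-1})$. By Markov's inequality, w.h.p.\ $\int\exp(\lambda Z)\,d\mu\le\exp(2\lambda^2T)$. On this event the variational formula for entropy gives, for all $x$ at once,
\[
\lambda\int Z\,d\mu_x\le2\lambda^2T+\mathrm{KL}(\mu_x\|\mu)\le2\lambda^2T+\tfrac12\lambda^2T\|x\|^2+\tfrac12\log\det(I+\Gamma).
\]
Put $\eta(v)^2=s^2\bff(v)^\top(I+\Gamma)^{-1}\bff(v)$. Then, for all $x$,
\[
\Big|Z(x)-\int Z\,d\mu_x\Big|\le\sum_{t\le T}\Big[\eta(V_t)+\int\eta p_t\,dP_V\Big].
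\]
The right side has conditional mean $2T\int\eta\,dP_V$. Moreover,
\[
\int\eta^2dP_V=s^2\operatorname{tr}[\Gamma(I+\Gamma)^{-1}]\le s^2\log\det(I+\Gamma)=o_p(1)
\]
by Lemma \ref{lem:rank}(ii). Since $\|\hat x\|\le KL$ w.h.p., we get $Z(\hat x)/T\le C\lambda+o_p(1)$. As $\lambda$ is arbitrary, $Z(\hat x)/T\le o_p(1)$.

For $P_V$-almost every $v$, the sequence $p_t(v)$ is stationary and ergodic with mean one. By the ergodic theorem and dominated convergence, $\E\int|T^{-1}\sum_tp_t-1|\,dP_V\to0$. Therefore
\[
\int\psi(\hat x,v)\,dP_V(v)\le\frac1T\sum_t\psi(\hat x,V_t)+o_p(1)\le\sqrt{B(\hat z)}+o_p(1)=o_p(1).
\]
Finally, $V_{T+1}$ has density $p_{T+1}$ given $\bU$ and all past factors and shocks. For any $A>0$,
\[
\E\psi(\hat x,V_{T+1})\le A\,\E\int\psi(\hat x,v)\,dP_V(v)+\E\int(p_1-A)_+\,dP_V .
\]
Let $n\to\infty$ and then $A\to\infty$. We obtain $\hat x^\top\bff(V_{T+1})=o_p(1)$, which is the last limit. \hfill$\square$

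\subsection{Proof of Proposition \ref{prop:eff}}

Part (i) holds because $\rho=\sqrt{\cV}$ when $\kappa=\infty$.

For (ii), completeness gives $\cV(W)=\cV(r)+\E[\sigma^2(W-r)^2]$ and $\Ent(W)=\Ent(r)+\E[W\log(W/r)]$. The perturbation $r(1+t\operatorname{sign}G)$ decreases $\rho$ from $\rho(r)>0$ at first order in $t$, and increases $\Ent$ only at second order. So $W^*\ne r$ and $\cV^*>\cV(r)$. Comparing $W^*$ with $r$ gives
\[
\rho(W^*)^2+\zeta\,\E[W^*\log(W^*/r)]\le\cV(r).
\]
As $\zeta\to\infty$, $W^*$ stays bounded in $L_2$ by \eqref{eq:coercive} and converges to $r$ in $L_1$ by Pinsker's inequality. Hence $\E[\sigma GW^*]\to0$ and $\limsup\cV^*\le\cV(r)$.

For (iii), the first-order condition for minimizing $\rho$ says that $\sigma W^*$ is the $L_2$ projection of $\sqrt{\cV^*/\kappa}\,G$ on $\sigma\cW$. Given $U$, this is a projection on the nonnegative functions with mean $\sigma r(U)$. It is obtained by adding a constant and taking the positive part. \hfill$\square$

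\section{Auxiliary Lemmas}

Fix an increasing sequence of finite partitions that generates the Borel sets of the space of $U$. For a probability measure $Q$, let $f_j(\cdot,v)$ be the $Q$-conditional expectation of $f(\cdot,v)$ given the $j$th partition, set to zero on null cells. Let $\tilde f_j=f-f_j$ and $d_j(u)=\int\tilde f_j(u,v)^2dP_V(v)$.

\begin{lemma}[Effective rank]\label{lem:rank}
(i) For every finite measure $\mu\ll Q$, $\int d_j\,d\mu\to0$ as $j\to\infty$.

(ii) With $\Gamma=\int\bff\bff^\top dP_V$, both $\log\det(I+\Gamma)$ and $\log\det(I+F^\top F/T)$ are $o_p(n)$.
\end{lemma}

\noindent\textbf{Proof.} For $\mu=Q$, (i) follows from martingale convergence and dominated convergence. It extends to $\mu\ll Q$ because $d_j\le4\int\bar f^2dP_V$.

For (ii), take $Q=P_0$. Then $\Gamma\preceq2\Gamma_j+2\tilde\Gamma_j$, where the two matrices are defined as $\Gamma$ from $f_j$ and $\tilde f_j$. The rank of $\Gamma_j$ is at most the number $N_j$ of cells, and its norm is at most $Cn$. Therefore
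\[
\log\det(I+\Gamma)\le\log\det(I+2\Gamma_j)+2\operatorname{tr}\tilde\Gamma_j\le N_j\log(1+Cn)+2\sum_id_j(U_i).
\]
By (i), $\E\log\det(I+\Gamma)=o(n)$. By concavity, $\E[\log\det(I+F^\top F/T)|\bU]\le\log\det(I+\Gamma)$. \hfill$\square$

\medskip
The next lemma is the Gaussian min-max theorem (Gordon, 1988; Thrampoulidis et al., 2015), applied to $\|y\|=\max_{\|u\|\le1}u^\top y$. Below, $\cG$ denotes a matrix of i.i.d.\ standard Gaussian entries.

\begin{lemma}[Gaussian comparison]\label{lem:gordon}
Let $\cS\subset\R^n$ be compact and $\nu\in\R^T$. Set
\[
\Xi=\min_{z\in\cS}\|\nu+\cG z\|,\qquad \xi=\min_{z\in\cS}\big(\big\|\nu+\|z\|h\big\|-g^\top z\big)_+ .
\]
Then $P(\Xi<t)\le2P(\xi\le t)$ for all $t$. If $\cS$ is convex, also $P(\Xi>t)\le2P(\xi\ge t)$.
\end{lemma}

In the next two lemmas, $\cE$ is any matrix of independent entries with mean zero, variance one and sub-Gaussian norm at most $K$.

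\begin{lemma}[Replacement of the shocks]\label{lem:lindeberg}
Let $\cE$ have at most $T$ rows and at most $n\le C_0T$ columns. Let $\|\nu\|_\infty\le A$, and let $\cS$ be a compact subset of $\{z:\|z\|\le L,\ |z_i|\le\beta_i\text{ for all }i\}$. Put $\Psi(\cE)=\min_{\cS}\|\nu+\cE z\|^2$. For every $\epsilon>0$ there are $c,\eta>0$, depending only on $(\epsilon,A,L,K,C_0)$, such that $\sum_i\beta_i^3\le\eta$ implies
\[
P\big(|\Psi(\cE)-\E\Psi(\cG)|>\epsilon T\big)\le2\exp(-cT).
\]
\end{lemma}

\noindent\textbf{Proof.} Write $e_t(z)=\nu_t+(\cE z)_t$. Let $\Psi_{-t}$ be the minimum without row $t$, attained at $z^{(t)}$. Then $0\le\Psi-\Psi_{-t}\le e_t(z^{(t)})^2$. Given the other rows, the right side has sub-exponential norm at most $C$. The martingale obtained by revealing the rows one at a time thus has conditionally sub-exponential increments. Bernstein's inequality gives $P(|\Psi-\E\Psi|>\epsilon T/2)\le2\exp(-cT)$.

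It remains to compare the means. Replace $\cS$ by a $\delta$-net $\mathcal N\subset\cS$ with at most $(1+2L/\delta)^n$ points. This changes each mean by at most $C\delta T$, because $\E\|\cE\|^2\le CT$. Next replace the minimum by
\[
\Psi_\lambda=-\lambda^{-1}\log\sum_{z\in\mathcal N}\exp\Big(-\lambda\sum_te_t(z)^2\Big),
\]
at a cost of at most $\lambda^{-1}\log|\mathcal N|$. Choose $\delta$ and then $\lambda$ so that the total cost is at most $\epsilon T/4$.

Let $\langle\cdot\rangle$ be the average over $\mathcal N$ with weights proportional to the summands, and let $\langle\cdot\rangle_{-t}$ be the same average with row $t$ omitted. Differentiating three times in the entry $(t,i)$ gives
\[
|\partial_{ti}^3\Psi_\lambda|\le C_\lambda\beta_i^3\big(1+\langle|e_t|^3\rangle\big)\le C_\lambda\beta_i^3\big(1+\langle|e_t|^3\rangle_{-t}\big).
\]
The second bound is Chebyshev's association inequality, as $|e_t|^3$ increases and $\exp(-\lambda e_t^2)$ decreases in $|e_t|$.

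Now replace the entries by Gaussian ones, one at a time, expanding $\Psi_\lambda$ to second order around a zero entry. The terms of order at most two have equal expectations. The weights in $\langle\cdot\rangle_{-t}$ do not depend on row $t$. For fixed $z$, both the entry and $e_t(z)$ have bounded sixth moments, also when the entry is shrunk toward zero. Each remainder therefore has expectation at most $C\beta_i^3$. The total is at most $CT\sum_i\beta_i^3\le\epsilon T/4$ for small $\eta$. \hfill$\square$

\begin{lemma}[Comparison in the presence of factors]\label{lem:compare}
Let $\cE$ be $T\times n$, where $T/n$ has a limit in $(0,\infty]$. Let $M$ be deterministic with $\log\det(I+M^\top M/T)=o(n)$. Let $\cS$ be deterministic nonempty compact subsets of $\{z:\|z\|\le L,\ \|Mz\|\le L\sqrt T\}$, and set
\[
\alpha=\alpha(\cS)=\E\min_{z\in\cS}\Big\{\sqrt{\|z\|^2+B(z)}-g^\top z/\sqrt T\Big\}.
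\]
\begin{itemize}
\item[(i)] We have $\min_{\cS}\|(M+\cE)z\|/\sqrt T\ge\alpha-o_p(1)$.
\item[(ii)] If $\cS$ is convex and $\sum_i\max_{\cS}|z_i|^3\to0$, then $\min_{\cS}\|\cE z\|/\sqrt T\le\alpha_++o_p(1)$.
\end{itemize}
\end{lemma}

\noindent\textbf{Proof.} The minimum in the definition of $\alpha$ is $L/\sqrt T$-Lipschitz in $g$, so it equals $\alpha+o_p(1)$.

Suppose first that $T/n\to\infty$. Let $\Pi$ project on the range of $M$, which has dimension at most $n$. The usual net arguments (Vershynin, 2018, Chapter 4) give $\|\cE^\top\cE/T-I\|=o_p(1)$ and $\|\Pi\cE\|=O_p(\sqrt n)$. Uniformly on $\cS$, we then have $\|(M+\cE)z\|^2/T=\|Mz\|^2/T+\|z\|^2+o_p(1)$, $\|\cE z\|^2/T=\|z\|^2+o_p(1)$ and $g^\top z/\sqrt T=o_p(1)$. Both claims follow.

Now let $T/n$ be bounded. For (ii), Lemma \ref{lem:gordon} with $\nu=0$ gives the claim for $\cG$. By Lemma \ref{lem:lindeberg}, $\Psi(\cG)/T$ and $\Psi(\cE)/T$ concentrate around the same number. This proves (ii).

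For (i), fix $\epsilon\in(0,1)$. We will choose $A$ large depending on $\epsilon$, and then $\Lambda$ large depending on both. In the rest of the proof, $C$ does not depend on $\epsilon$, $A$ or $\Lambda$.

\emph{Partition of $\cS$.} Give each $z\in\cS$ a label $(J,y,\mu)$. Here $J=\{i:|z_i|>\Lambda/\sqrt n\}$, so that $|J|\le L^2n/\Lambda^2$. The vector $y$ is the point closest to $z_J$ in an $\epsilon$-net of the ball of radius $L$ in $\R^J$. The vector $\mu$ is the point closest to $Mz$ in an $\epsilon\sqrt T$-net of the ellipsoid $\{Mz:\|z\|\le L\}$.

Let $s_k$ be the singular values of $M/\sqrt T$. Discard the axes with $Ls_k\le\epsilon/2$ and compare volumes on the others. This gives a net of the ellipsoid of log-cardinality at most
\[
\sum_{Ls_k>\epsilon/2}\log(6Ls_k/\epsilon)\le C_\epsilon\sum_k\log(1+s_k^2)=o(n).
\]
The number of labels is thus at most $\exp\{(c_\Lambda+o(1))n\}$, where $c_\Lambda\to0$ as $\Lambda\to\infty$.

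\emph{Removal of large rows.} Fix a label with a nonempty cell $\mathcal C$. Put $\nu=\mu+\cE_Jy$, where $\cE_J$ consists of the columns in $J$, and let $I=\{t:|\nu_t|\le A\}$. On the event $\|\cE\|\le C\sqrt T$, which is common to all labels, every $z\in\mathcal C$ satisfies
\begin{equation}\label{eq:cell}
\|(M+\cE)z\|\ge\|\nu_I+\cE_{I,J^c}z_{J^c}\|-C\epsilon\sqrt T .
\end{equation}
At most $CT/\sqrt A$ rows have $|\mu_t|>A^{1/4}$. For the others, $\E\nu_t^2=\mu_t^2+\|y\|^2$ and $\E\nu_t^4\le CA$, so $\E[\nu_t^21\{|\nu_t|>A\}]\le C/A$. Take $A$ large and apply Hoeffding's inequality. Outside an event of probability $2\exp(-cT)$, where $c$ does not depend on $\Lambda$,
\[
|I|\ge(1-\epsilon)T,\qquad \frac{\|\nu_I\|^2}T\ge\frac1T\sum_t\min(\mu_t^2,1)+\|y\|^2-\epsilon .
\]
These bounds imply, for all $z\in\mathcal C$,
\begin{equation}\label{eq:energy}
\big(\|\nu_I\|^2+|I|\,\|z_{J^c}\|^2\big)/T\ge\|z\|^2+B(z)-C\epsilon .
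\end{equation}

\emph{Comparison on a cell.} Condition on a value of $\cE_J$ for which these bounds hold. Let $\Psi$ be the infimum over $\mathcal C$ of the squared norm on the right of \eqref{eq:cell}. With $h\in\R^I$, the quantity $\big\|\nu_I+\|z_{J^c}\|h\big\|^2/T$ differs from the left side of \eqref{eq:energy} by $o_p(1)$, uniformly in $z$. For large $\Lambda$, w.h.p.\ $|g_J^\top z_J|\le L\|g_J\|\le\epsilon\sqrt T$. The minimum over $\mathcal C$ of the expression defining $\alpha$ is at least its minimum over $\cS$. So Lemma \ref{lem:gordon}, applied to the closure of $\{z_{J^c}:z\in\mathcal C\}$, gives
\[
\E\Psi(\cG)/T\ge(\alpha-C\sqrt\epsilon)_+^2-o(1).
\]
The error term is uniform over labels and over the values of $\cE_J$ considered.

Apply Lemma \ref{lem:lindeberg} with $\beta_i=\Lambda/\sqrt n$, for which $\sum_i\beta_i^3\to0$. For large $n$, we get $\sqrt{\Psi/T}\ge\alpha-C\sqrt\epsilon$ outside an event of probability $2\exp(-cT)$. Again $c$ does not depend on $\Lambda$. Choose $\Lambda$ so large that $c_\Lambda n\le cT/2$. A union bound over the labels and \eqref{eq:cell} show that w.h.p.\ $\min_{\cS}\|(M+\cE)z\|/\sqrt T\ge\alpha-C\sqrt\epsilon$. \hfill$\square$

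\begin{lemma}[Transfers within pairs]\label{lem:range}
Suppose that $N$ disjoint pairs of donors are chosen as a function of $\bU$, and that $N/T$ converges in probability to a constant greater than one. Let $\cD$ be the $N\times(T+1)$ matrix of within-pair differences of outcomes. There is $\tau>0$ such that, w.h.p., $\{\cD^\top y:\|y\|_\infty\le1\}$ contains the centered ball of radius $\tau N$.
\end{lemma}

\noindent\textbf{Proof.} By duality, it suffices to show that $\|\cD u\|_1\ge\tau N$ for all unit vectors $u$. Condition on $(\bU,\bV)$. A linear combination, with coefficients of unit norm, of independent variables with densities at most $K$ has density at most $\sqrt2K$ (Rudelson and Vershynin, 2015). For fixed $u$, the coordinates of $\cD u$ are thus independent with bounded densities. The volume of the $\ell_1$ ball gives $P(\|\cD u\|_1\le sN)\le(Cs)^N$ for all $s>0$.

Let $\cD_f$ be the conditional mean of $\cD$, and define $\|u\|_*^2=\|u\|^2+\|\cD_fu\|^2/T$. By comparison of volumes, for $\tau\le1$ the unit sphere has a $\tau$-net in this norm of cardinality at most
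\[
(3/\tau)^{T+1}\det(I+\cD_f^\top\cD_f/T)^{1/2}=(3/\tau)^{T+1}\exp(o(n)).
\]
The last equality uses $\cD_f^\top\cD_f\preceq2FF^\top$ and Lemma \ref{lem:rank}(ii), both with $T+1$ dates.

W.h.p.\ $\|\cD-\cD_f\|\le C\sqrt T$, and then $\|\cD u\|_1\le C_1N\|u\|_*$ for all $u$. If a unit vector has $\|\cD u\|_1<\tau N$, some point of the net has $\|\cD u\|_1\le(1+C_1)\tau N$. This has probability at most $(C\tau)^N(3/\tau)^{T+1}\exp(o(n))$. Since $\lim N/T>1$, the bound tends to zero for small $\tau$. \hfill$\square$

\end{document}
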